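\documentclass[centertags,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}

\def\F{\mathbb F}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\gm{\mathfrak m}
\def\fq{\mathbb F_{q^2}}
\def\div{{\rm div}}
\def\ch{{\rm ch}}
\def\fr{{\rm Fr}}

\begin{document}

\title[Curves close to the Hasse--Weil bound]{On curves close to the
Hasse--Weil bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Math. Subj. Class.: Primary 11G20, Secondary 14G15}

\begin{abstract}
An $\fq$-maximal curve of large genus is known to be a quotient of the
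Hermitian curve. We obtain this conclusion without assuming maximality.
There is an absolute constant $c>0$ such that, for large $q$ and in every
characteristic, a curve over $\fq$ of genus $g$ and gonality at most
$q^{1+c}$ with at least $\max\{\frac74gq,q^{3-c}\}$ rational points is a
quotient of the Hermitian curve. Apart from these quotients, a plane curve
of any degree $n$ has at most $\frac12n^2q+q^{3-c}$ rational points, and
the constant $\frac12$ is sharp. For a nonsingular curve of degree at most
$q^{1+c}$, the number of rational points is either less than $q^{3-c}$ or
asymptotic to $2gq/\delta$ for an integer $\delta$.
\end{abstract}

\maketitle

{\bf 1.} Let $q$ be a power of a prime $p$. Curves are projective and
geometrically irreducible, and they are nonsingular unless we speak of
plane curves. The number $N$ of rational points of a curve $\cX$ of genus
$g$ over $\fq$ satisfies the Hasse--Weil bound
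$$
N\le q^2+1+2gq\, ,
$$
and $\cX$ is {\em maximal} when equality holds. The basic example is the
Hermitian curve
$$
\cH:\quad X_0^{q+1}+X_1^{q+1}+X_2^{q+1}=0\, ,
$$
which has genus $q(q-1)/2$ and $q^3+1$ rational points. All its
automorphisms are defined over $\fq$. A {\em Hermitian quotient} is a curve
$\fq$-isomorphic to $\cH/G$ for some group $G$ of automorphisms. Such a
curve is maximal \cite[Prop. 6]{lachaud}.

The converse has been established in steps for large genus. The largest
genus of a maximal curve is that of $\cH$ \cite{ihara}, and only $\cH$
attains it \cite{r-sti}. The second largest is attained only by the
quotient of $\cH$ by an involution. This was proved in \cite{fgt} for $q$
odd, by Abd\'on and Torres \cite{at} for $q$ even under a hypothesis on
non-gaps, and without that hypothesis in \cite{kt2}. Giulietti and
Korchm\'aros \cite{gk} found, for cubes $q>8$, maximal curves of genus
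$g_*=(q^{5/3}-2q+q^{2/3})/2$ which are not covered by $\cH$. Recently Ma
and Wang \cite[Thm. A]{mw} proved that for $q\ge125$ every maximal curve of
genus greater than $g_*$ is a Hermitian quotient.

This theory rests on two properties of a maximal curve, where
$P_0\in\cX(\fq)$ and $\fr$ is the Frobenius morphism over $\fq$
\cite{fgt}, \cite{kt1}:
\begin{enumerate}
\item[(1.1)] $qP+\fr(P)\sim(q+1)P_0$ for every $P\in\cX$,
\item[(1.2)] $|(q+1)P_0|$ embeds $\cX$ as a curve of degree $q+1$.
\end{enumerate}
Property (1.1) is equivalent to maximality, so it is lost as soon as one
rational point is missing. Thus the results above do not say whether other
curves can come close to the bound. We show that no curve of small gonality
does. By {\em gonality} we mean the least degree of a nonconstant function
in $\fq(\cX)$; for a maximal curve it is at most $q+1$.

In the three theorems below $c>0$ is an absolute constant, and $q$ is any
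prime power exceeding an absolute constant.

\begin{theorem}\label{thm1}
Let $\cX$ be a curve over $\fq$ of gonality at most $q^{1+c}$ such that
$$
N\ge q^{3-c}\qquad\text{and}\qquad N\ge\tfrac74\,gq\, .
$$
Then $\cX$ is a Hermitian quotient. In particular, $\cX$ is maximal.
\end{theorem}

So seven eighths of the Hasse--Weil bound force equality in it. The theorem
applies to every cover of the line of degree at most $q^{1+c}$, whatever
its equations are. For instance, if $q=2^t$, such a cover of genus
$q(q-2)/4$ with at least $\frac74gq$ rational points is the curve
$\sum_{i=1}^ty^{q/2^i}=x^{q+1}$, by \cite[\S5]{at}. For embedded curves we
can determine the exact threshold, which is one half of the bound.

\begin{theorem}\label{thm2}
Let $\cX\subset\P^r$ be a nonsingular curve over $\fq$ of degree at most
$q^{1+c}$ with $N\ge q^{3-c}$. Then there is an integer $\delta\ge1$ such
that
$$
\Big|N-\frac{2gq}{\delta}\Big|\le q^{11/4}\, ,
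$$
and $\delta=1$ if and only if $\cX$ is a Hermitian quotient.
\end{theorem}

\begin{theorem}\label{thm3}
Let $\cX$ be the nonsingular model of a plane curve over $\fq$ of arbitrary
degree $n$. If $\cX$ is not a Hermitian quotient, then
$$
N\le\tfrac12\,n^2q+q^{3-c}\, .
$$
\end{theorem}

In \S6 we show that every $\delta$ occurs in Theorem \ref{thm2}, that the
constant $\frac12$ in Theorem \ref{thm3} is best possible, and that
$\frac74$ in Theorem \ref{thm1} cannot be replaced by a number less than
$\frac43$. We do not know whether the hypothesis on the gonality can be
dropped. The constant $c$ is effective but small, and for curves assumed to
be maximal the range of \cite{mw} is wider than ours.

Three arguments take the place of (1.1) and (1.2). Bogomolov's inequality
on $\cX\times\cX$, used in the spirit of Reider \cite{reider}, produces a
second function of small degree from a given one. The St\"ohr--Voloch
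theorem \cite{sv} then leads to a relation $H(x,y;x^q,y^q)=0$ of small
degree, that is, to a two-parameter family of plane curves. Finally, we
show that if this family does not come from the lines of a plane, then the
genus exceeds $N/2q$ by a fixed proportion. The broad plan of \S\S3--4 is
also that of Ma and Wang for maximal curves \cite[\S\S9--13]{mw}: heights
show that a member of the family is determined by a tangent direction, one
studies the poles of its Taylor coefficients, and one realizes the members
as images of lines. We use none of their results. The last step is an
analogue in characteristic $p$ of Cartan's theorem that a projective
structure whose dual is projective is flat \cite{cartan}; see also
\cite{mckay}.
\smallskip

{\bf 2. Proof of Theorem \ref{thm1}.} Put $k=\bar\F_q$ and $K=k(\cX)$. We
work with a real parameter $\Lambda\ge2$ and assume $q\ge\Lambda^C$, where
$C$ is a large absolute constant to be chosen last. The notations $u\ll v$
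and $u=O(v)$ mean that
$$
|u|\le\Lambda^{C'}v
$$
for an absolute constant $C'$ independent of $C$. The theorems follow on
taking $c=1/C$ and $\Lambda=q^c$. The following result is proved in \S3.

\begin{proposition}\label{prop1}
Suppose that $\cX$ has a plane model over $\fq$ of degree $n\le\Lambda q$
and that $N\ge q^3/\Lambda$. If $\cX$ is not a Hermitian quotient, then
$N\le\frac32gq+O(q^{8/3})$.
\end{proposition}

To apply it we need two functions of small degree. We will use a standard
property of the spaces $W_r$ of binary forms of degree $r$ over a field.

\begin{fact}\label{fact1}
If $0\ne I\subseteq W_r$, then $\dim IW_1\ge\dim I+1$. If equality holds,
then $I=\Psi W_{\dim I-1}$ for some form $\Psi$.
\end{fact}

\begin{proof}
Define $I'$ by $X_0X_1I'=X_0I\cap X_1I$. As $X_0I\ne X_1I$, we have
$\dim I'\le\dim I-1$, which is the inequality. If equality holds and
$I'\ne0$, then $I'W_1=I$, and we conclude by induction.
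\end{proof}

\begin{lemma}\label{lemma1}
Suppose that $N\ge\max\{q^3/\Lambda,\frac74gq\}$, and let $x\in\fq(\cX)$ be
a separating function of degree $n\le\Lambda q$. Then there is
$y\in\fq(\cX)$ of degree $\ll q$ such that $[K:k(x,y)]\ll1$.
\end{lemma}

\begin{proof}
From $N\le n(q^2+1)$ we get $n\gg q$ and $g\ll q^2$. We work on the surface
$S=\cX\times\cX$ over $\fq$. Degrees and slopes are computed against the
sum $L$ of a fibre of each projection, so $L^2=2$.

{\em Step 1.} Let $\Delta$ be the diagonal, $\Gamma_1=\{(P,\fr P)\}$ and
$\Gamma_2=\{(\fr P,P)\}$. Then $\Delta^2=2-2g$, $\Gamma_i^2=q^2(2-2g)$ and
$\Delta\cdot\Gamma_i=N$. Put $D_1=\Gamma_1+(q-1)\Delta$, $D_2=\Gamma_2$,
and let $\phi_i:S\to\P^1$ be the $i$th projection followed by $x^q$. For
$1\le r\le r_1:=\lfloor q/(40\Lambda^2)\rfloor$, let $\cE_r$ be the kernel
of the evaluation map
$$
W_r\otimes\cO_S\longrightarrow
\phi_1^*\cO(r)|_{D_1}\oplus\phi_2^*\cO(r)|_{D_2}\, .
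$$
Its degree is $-2q(q+1)$. The cokernel has finite length $\ell$. If $P$ is
rational, then $D_1\cap D_2$ is, near $(P,P)$, a subscheme of length $q$ of
the smooth curve $\Gamma_2$. Being $q$th powers, $\phi_1$ and $\phi_2$ are
equal to the same constant on it. Hence $\ell\ge qN$, and
\begin{align*}
\ch_2(\cE_r)&=\ell+\sum_{i=1}^2\big(\tfrac12D_i^2-\phi_i^*\cO(r)\cdot
D_i\big)\\
&\ge(2q-1)N-3gq^2-rnq(q+1)\ \ge\ qN/5\, ,
\end{align*}
because $3gq\le\frac{12}7N$ and $2rnq\le N/20$.

Let $F$ be the absolute Frobenius of $S$. By Langer \cite[Thms. 2.7 and
3.2]{langer}, for large $m$ the Harder--Narasimhan quotients of all the
$F^{m*}\cE_r$ are strongly semistable and satisfy Bogomolov's inequality.
Let $\rho_i$ be their ranks and $-p^m\mu_i$ their slopes. Then $\mu_i\ge0$
and $\sum\rho_i\mu_i=2q(q+1)$. Bogomolov's inequality and the Hodge index
theorem give $\ch_2(\cE_r)\le\frac14\sum\rho_i\mu_i^2$. Therefore
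$$
\max\mu_i\ge2\theta\, ,\qquad\text{where}\quad\theta:=q^2/(6\Lambda)\, .
$$

{\em Step 2.} For $\theta\le\mu\le2\theta$, let $I_r(\mu)\subset
W_r\otimes\fq(S)$ be the generic fibre of the step of the filtration made
of the quotients with $\mu_i<\mu$. Its codimension $h_r(\mu)$ lies between
$1$ and $b:=\lceil13\Lambda\rceil$, and is non-increasing in $\mu$.
Multiplication by a variable maps $\cE_r$ to $\cE_{r+1}$ and respects the
filtrations, so $I_r(\mu)W_1\subseteq I_{r+1}(\mu)$. By Fact \ref{fact1},
$h_r(\mu)$ is also non-increasing in $r$ for $r\ge b$.

Put $\theta_j=(1+j/b)\theta$ for $0\le j\le b$. Since
$\sum_jh_r(\theta_j)\le b(b+1)$, there is $r\in[r_1/2,r_1)$ with
$h_r(\theta_j)=h_{r+1}(\theta_j)$ for all $j$. For some $j$ we also have
$h_r(\theta_j)=h_r(\theta_{j+1})=:d$. Let $\cG\subset F^{m*}\cE_r$ be the
corresponding step. Then
\begin{enumerate}
\item[(i)] its generic fibre $I$ satisfies $\dim IW_1=\dim I+1$;
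\item[(ii)] $\deg(F^{m*}\cE_r/\cG)\le-p^m\theta$;
\item[(iii)] $\mu_{\min}(\cG)-\mu_{\max}(F^{m*}\cE_r/\cG)\ge p^m\theta/b$.
\end{enumerate}
The sheaf $\Omega_S$ is a sum of two line bundles of degree $2g-2$. So if
$m>0$ and $p^m\theta/b>2g-2$, then by (iii) the map
$\cG\to(F^{m*}\cE_r/\cG)\otimes\Omega_S$ induced by the canonical
connection is zero. By Cartier descent \cite[Thm. 5.1]{katz}, $\cG$ is then
the pull-back of a saturated subsheaf of $F^{(m-1)*}\cE_r$, which inherits
(i)--(iii) with $m-1$ in place of $m$. We may thus assume $p^m\ll1$.

By (i), $I=\Psi W_{r-d}$ for a form $\Psi$ of degree $d$. Regard its
coefficients as sections, without common divisorial zeros, of a line bundle
$M$; in particular $M$ is nef. The saturation of $\cG$ in $W_r\otimes\cO_S$
is $\cG'=M^{-1}\otimes\Psi W_{r-d}$. By (ii),
$$
-(r-d+1)\deg M=\deg\cG'\ge\deg\cG\ge-2p^mq(q+1)\, .
$$
Hence $\deg M\ll q$ and $M^2\ll q^2$.

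{\em Step 3.} If $\Psi(\phi_i^{p^m})$ does not vanish on $\Gamma_i$, then
$\cG'/\cG$ has length $p^m$ at the generic point of $\Gamma_i$. Were this so
for both $i$, we would have $\deg\cG\le-2p^m(q^2+1)$, contrary to (ii). The
rest of the argument is symmetric in the two factors, so suppose that it
vanishes on $\Gamma_1$. With $q'=p^mq$ this reads
\begin{equation}\label{eq1}
\Psi(P,\fr P;x(P)^{q'})=0\qquad(P\in\cX)\, .
\end{equation}
The section $\Theta(P_1,P_2)=\Psi(P_1,P_2;x(P_2)^{q'})$ is not zero, since
a linear factor of $\Psi$ with root $x(P_2)^{q'}$ would force
$\deg M\ge q'n\gg q^2$. So $\Theta$ vanishes identically on only $O(q^2)$
fibres $\cX\times\{P_2\}$. The coefficients of $\Psi$ have $O(q^2)$ common
zeros, and $x$ has $O(q^2)$ poles and ramification points. As $N\gg q^3$,
there is a rational point $P_0$ at which $x$ is finite and unramified, with
$\Theta(\cdot,P_0)\ne0$, and with $\psi(P_0,P_0)\ne0$ for some coefficient
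$\psi$ of $\Psi$.

The function $y=\Theta(\cdot,P_0)/\psi(\cdot,P_0)$ has degree $\ll q$. Both
$\fr P$ and $x(P)^{q'}$ are constant on the subscheme $qP_0$, so by
(\ref{eq1}) the function $y$ has a zero of order at least $q$ at $P_0$. The
extension $K/k(x,y)$ is unramified at $P_0$. Hence $[k(x,y):k(y)]\ge q$,
and the lemma follows.
\end{proof}

Now let $\cX$ be as in Theorem \ref{thm1}. A function $x$ of least degree
is separating. Let $y$ be given by Lemma \ref{lemma1}, let $\cX_0$ be the
curve with function field $\fq(x,y)$, and let $g_0$ and $N_0$ be its genus
and number of rational points. The cover $\cX\to\cX_0$ is separable of
degree $\kappa\ll1$, so $N_0\ge N/\kappa\gg q^3$ and
$N_0\ge\frac74(g_0-1)q$. By Proposition \ref{prop1}, with a power of
$\Lambda$ in place of $\Lambda$, we have $\cX_0=\cH/G$ for some $G$.

Here $N_0=(q+1)^2+q(2g_0-2)$ and $|G|N_0\ge q^3+1$. The Hurwitz formula
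then shows that $|G|\ll1$, that the different of $\cH\to\cX_0$ has degree
$O(q)$, and that $|G|N_0=q^3+O(q^2)$. So all but $O(q^2)$ rational points of
$\cX_0$ split completely in $\cH$. The group $G$ permutes transitively the
components of the normalization of $\cX\times_{\cX_0}\cH$. One of them has
a rational point, so all are defined over $\fq$. Let $\cY$ be one of them,
of degree $l$ over $\cX$. Its invariants satisfy
$$
N_1\ge lN-O(q^2)\, ,\qquad g_1\le lg+O(q)\, ,\qquad\text{so}\qquad
N_1\ge\tfrac74g_1q-O(q^2)\, .
$$
On the other hand, as in \cite{ihara}, the Cauchy--Schwarz inequality and
$\#\cY(\F_{q^4})\ge0$ give
$$
(N_1-q^2-1)^2\le g_1(q^4+1+2g_1q^2)\, .
$$
If $\cY\to\cH$ had degree at least two, then $g_1\ge q^2-q-1$, and the
right side would be at most $(3+O(1/q))g_1^2q^2$. This is impossible, as
$(7/4)^2>3$. Hence $\cY\cong\cH$, and $\cX$ is an intermediate curve of the
Galois cover $\cH\to\cX_0$. This proves Theorem \ref{thm1}.
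\smallskip

{\bf 3. Proof of Proposition \ref{prop1}.} Let $f(x,y)=0$ be the plane
model. After a linear change of coordinates over $\fq$, both $x$ and $y$
are separating. From $N\le n(q^2+1)$, $g\le n^2$ and the Hasse--Weil bound
we have
$$
q\ll n\ll q\, ,\qquad q^2\ll g\ll q^2\, .
$$
The {\em height} $h$ of a finite subset of $K$ is the degree of the least
effective divisor bounding the poles of its elements. The height of a
polynomial over $K$ is that of its coefficients. By Gauss's lemma, a factor
of $G$, scaled to have a coefficient equal to $1$, has height at most
$h(G)$. This bounds in particular the roots of a polynomial in one
variable. We write $G^{(q)}$ for $G$ with its coefficients raised to the
$q$th power.

Let $E$ be the divisor cut out by the line at infinity. The divisors
$R_x=\div(dx)+2E$ and $R_y=\div(dy)+2E$ are effective. With $s=dy/dx$ and
$R_0=\min\{R_x,R_y\}$ we have
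\begin{equation}\label{eq2}
R_x=(s)_\infty+R_0\, ,\qquad 2g-2+2n=h(s)+\deg R_0\, .
\end{equation}
Let $D^j$ be the $j$th Hasse derivative with respect to $x$. Then
\begin{equation}\label{eq3}
(D^jy)_\infty\le jR_x+\max_{1\le i<j}(D^iy)_\infty\, .
\end{equation}
Indeed, let $x_i,y_i$ $(i\ge1)$ be the Hasse derivatives with respect to a
local parameter at a point $P$. Their valuations are at least $-2iv_P(E)$.
The chain rule gives $y_j=x_1^jD^jy+\sum_{i<j}p_{ij}D^iy$, with $p_{ij}$
isobaric of weight $j$ in $x_1,x_2,\dots$, and (\ref{eq3}) follows.

For $w\in K$ put $\tilde w=\sum_j(D^jw)u^j\in K[[u]]$. The {\em order} of
$G\in K[U,V]$ is the order of $G(\tilde x,\tilde y)$ in $u$. By B\'ezout's
theorem, two coprime polynomials cannot both have order greater than the
product of their degrees. If $q'$ is a power of $p$ and $G\in K^{q'}[U,V]$
vanishes at $(x,y)$, then $G$ has order at least $q'$.

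We need two lemmas. The first is a weak form of Halphen's bound, valid in
every characteristic.

\begin{lemma}\label{lemma2}
Consider an integral, possibly singular, curve in $\P^3$ over an
algebraically closed field, of degree at most $m$ and geometric genus $g$.
If $g-1\ge3m^{3/2}$, then it lies on a surface of degree at most
$m^2/(g-1)$.
\end{lemma}

\begin{proof}
Take a surface of least degree $t$ containing the curve. It is integral,
and it is smooth at the generic point of the curve. From
$\binom{t+2}3\le(t-1)m+1$ we get $t\le\sqrt{6m}$. On the minimal resolution
of its normalization, let $L$ be the hyperplane class and $\Gamma$ the
strict transform of the curve. The canonical class is $(t-4)L$ minus an
effective divisor lying over the singular locus. Adjunction and the Hodge
index theorem give $2g-2\le\Gamma^2+tm\le m^2/t+g-1$.
\end{proof}

The second is a quantitative form of N\'eron's quasi-equivalence of
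heights. The method of proof is that of Habegger \cite{habegger}. The degree
of a constant function is zero.

\begin{lemma}\label{lemma3}
Let $Q\in K[U,V]$ be absolutely irreducible of degree $d$, let $T\in K^2$
be a zero of $Q$, and let $\phi=\phi_1/\phi_2$ with $\phi_2(T)\ne0$. Suppose
that $Q,\phi_1,\phi_2$ have degrees $\ll1$ and heights $\ll h_0$, and that
$h(T)\ll qh_0$. If $\deg\phi$ is the degree of $\phi$ on the curve $Q=0$,
then
$$
h(\phi(T))=\frac{\deg\phi}d\,h(T)+O(q^{2/3}h_0)\, .
$$
\end{lemma}

\begin{proof}
After a general linear change over $k$, the polynomial $Q$ involves $V^d$,
and the first coordinate $v$ of $T$ has height $h(T)$. Put $w=\phi(T)$. Let
$R(U,W)$ be the irreducible relation between $U$ and $\phi$ on the curve. It
divides ${\rm Res}_V(Q,W\phi_2-\phi_1)$, so it has degree $\ll1$ and, once
scaled, height $\ll h_0$. If $i=\deg_UR$ and $j=\deg_WR$, then
$i/j=\deg\phi/d$. The case $i=0$ is clear, so let $i\ge1$. From $R(v,w)=0$
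we get $h(w)\ll h(v)+h_0$ and $h(v)\ll h(w)+h_0$. By symmetry it suffices to
prove that $h(w)\le(i/j)h(v)+O(q^{2/3}h_0)$.

Put $l=\lceil q^{1/3}\rceil$ and $r=\lfloor li/j\rfloor$. Consider the
equation
$$
F_1W^l+F_2=F_3R\, ,
$$
where $F_1,F_2$ have bidegree at most $(r,j-1)$ and $F_3$ has bidegree at
most $(r-i,l-1)$. It is a system of $O(l^2)$ linear equations, and the
unknowns outnumber the equations by $(r+1)j-il>0$. By Cramer's rule it has
a nonzero solution of height $\ll l^2h_0$. Here $F_1\ne0$, as
$\deg_WF_2<j$. If $F_1(v,w)=0$, then $v$ is a root of
${\rm Res}_W(R,F_1)\ne0$, so $h(v)$ and $h(w)$ are $O(l^2h_0)$. Otherwise
$w^l=-F_2(v,w)/F_1(v,w)$, whence $l\,h(w)\le r\,h(v)+j\,h(w)+O(l^2h_0)$.
Both cases give the assertion.
\end{proof}

Put $z=(x,y;x^q,y^q)$. For $F\in k[U,V,A,B]$ let
$F^*(U,V;A,B)=F^{(q)}(A,B;U,V)$.

\begin{claim}\label{claim1}
There is an irreducible $H\in k[U,V,A,B]$ of degree $e\ll1$ with $H(z)=0$.
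Moreover:
\begin{enumerate}
\item every polynomial over $k$ of degree at most $\sqrt q$ vanishing at
$z$ is a multiple of $H$;
\item $H^*$ is a scalar multiple of $H$;
\item none of the partial derivatives $H_U,H_V,H_A,H_B$ vanishes at $z$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $m=\lceil8\Lambda^2\rceil$. The plane curves of degree $m$ cut out a
linear series of dimension $r=m(m+3)/2$. If $\epsilon_r$ is its largest
order, then \cite[Prop. 2.1 and Thm. 2.13]{sv} give
$$
N\le(2g-2)\epsilon_r+(q^2+r)mn/r\le2g\epsilon_r+N/2\, .
$$
So $\epsilon_r\gg q$, and there is an irreducible $G\in K[U,V]$ of degree
at most $m$ and order $\gg q$. Among polynomials of degree at most
$\deg G$, it is the only one up to a scalar with order greater than $m^2$.
By (\ref{eq3}) and Cramer's rule we can scale it so that $h(G)\ll q^2$.

A power of $G$ of degree $\ll1$ has order at least $q$. The map
$w\mapsto\tilde w$ induces an isomorphism $K\otimes_{K^q}K\cong K[u]/(u^q)$.
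Hence some irreducible $G_0\in K^q[U,V]$ of degree $\ll1$, with a
coefficient equal to $1$, vanishes at $(x,y)$. By B\'ezout's theorem $G$
divides $G_0$. Then $G_0$ divides $G^q$, so it is a scalar multiple of a
power of $G$. Therefore $G_0=G_1^{(q)}$ with $h(G_1)\ll q$.

Extend the constants to the algebraic closure of $k(U,V)$, and apply Lemma
\ref{lemma2} to the image of $(1:x:y:G_1(U,V))$. We obtain a linear
dependence among the monomials of degree $\ll1$ in $x,y,G_1$. Expanding in
a $k$-basis of $K$ and using Cramer's rule, we can take its coefficients in
$k[U,V]$, of degree $\ll1$. Thus
$$
\sum_jS_j(U,V;x,y)\,G_1(U,V)^j=0\quad\text{in }K[U,V]\, ,
$$
with polynomials $S_j$ over $k$ of degree $\ll1$. After division by a power
of $G_1$ we have $S_0\ne0$. Raise the coefficients of this identity to the
$q$th power and put $(U,V)=(x,y)$. The result is $S_0^{(q)}(z)=0$, and we
take for $H$ an irreducible factor of $S_0^{(q)}$ vanishing at $z$.

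(1) Otherwise, eliminating $V$ gives a nonzero polynomial
$\sum R_i(A,B)U^i$ of degree at most $e\sqrt q<\min\{q,n\}$ vanishing at
$z$. As $x$ has degree $q$ over $K^q$, all $R_i(x^q,y^q)$ vanish. This is
impossible, because $(x^q,y^q)$ is a generic point of a curve of degree
$n$.

(2) At a rational point outside $E$, the function $H^*(z)$ takes the same
value as $H(z)^q$. So it has at least $N-n$ zeros. Its height is $O(q^2)$,
so it is zero, and (1) applies.

(3) As $H$ is not a $p$th power, (2) shows that $H_U$ or $H_V$ is nonzero.
By (1) it is nonzero at $z$. Since $H_U(z)dx+H_V(z)dy=0$, both are. Now use
(2) and (1) again.
\end{proof}

Let $Z\subset\A^2\times\A^2$ be the hypersurface $H=0$ and $\cK=k(Z)$. Let
$\cC$ be the component through $(x^q,y^q)$ of the plane curve
$H(x,y;A,B)=0$ over $K$. It has a simple $K$-point, so it is absolutely
irreducible. Let $Q$ be its equation, scaled so that $h(Q)\ll q$ and one
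coefficient is $1$, and let $d=\deg Q$.

Call $\phi\in\cK$ {\em small} if it is a quotient of polynomials of degree
$\ll1$. By Claim \ref{claim1}(1), a small function has a value $\phi(z)\in
K$ and a restriction to $\cC$, whose degree we denote by $\deg\phi$. Put
$$
\sigma=-H_U/H_V\, ,\qquad\tau=-H_A/H_B\, ,\qquad\delta=\deg\sigma\, .
$$
Note that $\sigma(z)=s$.

\begin{claim}\label{claim2}
The curve $Q^{(q)}=0$ is the component of $H(U,V;x^q,y^q)=0$ through
$(x,y)$, and it contains $(x^{q^2},y^{q^2})$. We have
$N=q^2n/d+O(q^{8/3})$, and for small $\phi$,
\begin{equation}\label{eq4}
q\,h(\phi(z))=N\deg\phi+O(q^{8/3})\, .
\end{equation}
In particular $q\,h(s)=\delta N+O(q^{8/3})$.
\end{claim}

\begin{proof}
The polynomial $Q^{(q)}$ vanishes at $T=(x^{q^2},y^{q^2})$, and it divides
$H(U,V;x^q,y^q)$ by Claim \ref{claim1}(2). So $Q^{(q)}(x,y)$ vanishes at
every rational point where $x$, $y$ and the coefficients of $Q$ are
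regular. Having height $O(q^2)$, it is zero. By Claim \ref{claim1}(3),
$(x,y)$ is a simple point.

It follows that $(V-y)/(U-x)$ has degree $d-1$ on $Q^{(q)}=0$. Its value at
$T$ is $w=(y^{q^2}-y)/(x^{q^2}-x)$, and Lemma \ref{lemma3} with $h_0=q^2$
gives $h(w)=(1-1/d)q^2n+O(q^{8/3})$. On the other hand, $q^2n-h(w)$ is the
degree of the divisor of common zeros of $x^{q^2}-x$ and $y^{q^2}-y$. This
is the sum of the multiplicities of the affine rational points of $f=0$,
which is $N+O(n^2)$. This gives the formula for $N$. Finally, (\ref{eq4})
follows from it and from Lemma \ref{lemma3} applied to $\cC$ and
$(x^q,y^q)$, with $h_0=q$.
\end{proof}

\begin{claim}\label{claim3}
If $\delta=0$, then $\cX$ has another plane model over $\fq$, of degree
$\ll q$, for which $\delta\ge1$.
\end{claim}

\begin{proof}
If $Q$ has coefficients in $K^{q'}$, then $Q^{(q)}$ has order at least
$qq'$, so $qq'\le dn$. Thus there is a largest such power $q'$ of $p$, and
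$q'\ll1$. Write $Q=Q_1^{(q')}$, and let $Q_1'$ be obtained by applying
$d/dx$ to the coefficients of $Q_1$. It is nonzero, and it is coprime to
$Q_1$ because $Q_1$ has a coefficient equal to $1$. Both polynomials vanish
at $(x^{q/q'},y^{q/q'})$, a point of height $\gg q^2$. Taking resultants,
we find $h(Q_1')\gg q^2$. So some coefficient $w$ of $Q_1$ has $h(w)\ll q$
and $h(dw/dx)\gg q^2$. By the uniqueness of $H$ and $\cC$, we have
$w\in\fq(\cX)$.

For all but at most $n$ values of $\gamma\in\fq^*$, the functions $x$ and
$y+\gamma w$ generate $K$. As $h(s)\ll q^{5/3}$, the new slope
$s+\gamma\,dw/dx$ has height $\gg q^2$. Now apply Claim \ref{claim2} to the
new model.
\end{proof}

If $\delta\ge2$, then (\ref{eq2}) and Claim \ref{claim2} give
$N\le gq+O(q^{8/3})$. So for the rest of this section and in \S4 we assume
$\delta=1$, that is, $K(\cC)=K(\sigma)$. Let $\cK_1$ be the algebraic
closure of $k(U,V)$ in $\cK$. As $H_B\ne0$, it is separable over $k(U,V)$,
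and $A$ is a separating variable of $\cK/\cK_1$.

\begin{claim}\label{claim4}
We have $\cK=\cK_1(\sigma)$. If $\phi$ is small, then its denominator as a
rational function of $\sigma$ has the same degree in $\cK_1(\sigma)$ as in
$K(\sigma)$.
\end{claim}

\begin{proof}
Let $\partial^i$ be the Hasse derivatives of $\cK/\cK_1$ with respect to
$A$. For $i\ll1$ they take small functions to small functions, and they
commute with restriction to $\cC$. In particular $\partial^1\sigma\ne0$, so
$\sigma\notin\cK_1$.

Let $\phi_1,\dots,\phi_m$ be polynomials of degree at most $l$, with
$l,m\ll1$. By B\'ezout's theorem, they are linearly dependent over $\cK_1$
in $\cK$ if and only if the matrix $(\partial^i\phi_j)_{i\le le}$ has rank
less than $m$. Likewise they are dependent over $K$ on $\cC$ if and only if
its value at $z$ has rank less than $m$. The minors are small, so by Claim
\ref{claim1}(1) the two conditions are equivalent. Apply this, after
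clearing denominators, to the relations $\phi F_2(\sigma)=F_1(\sigma)$ with
prescribed bounds $\ll1$ on $\deg F_1$ and $\deg F_2$. Taking $\phi=A,B$
gives the first assertion, and general $\phi$ gives the second.
\end{proof}

Define $c_j\in\cK$ by
$$
H\Big(U+u,\,V+\sum_{j\ge1}c_ju^j;\,A,B\Big)=0\, .
$$
Then $c_1=\sigma$, and for $j\ll1$ the function $c_j$ is small and
$c_j(z)=D^jy$. Let $m_j$ be the degree of the denominator of $c_j$ as a
rational function of $\sigma$. Define $c_j'$ and $m_j'$ in the same way with
$U$ and $V$ interchanged, so that $1/\sigma$ takes the place of $\sigma$.
We say that $Z$ is {\em regular to order $j$} if $m_i=m_i'=0$ for all
$i\le j$. The next result is proved in \S4.

\begin{proposition}\label{prop2}
\begin{enumerate}
\item If $Z$ is regular to order $\nu-1$ and $m_\nu>0$, then
$m_\nu\ge\lfloor\nu/2\rfloor$.
\item If $Z$ is regular to order $4e^{24}$, then $\cX$ is a Hermitian
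quotient.
\end{enumerate}
\end{proposition}

\begin{claim}\label{claim5}
Suppose that $\delta=1$ and $\cX$ is not a Hermitian quotient. After
interchanging $x$ and $y$ if necessary, there is $\nu$ with $2\le\nu\ll1$
and the following property. If $R$ is an effective divisor such that
$$
(D^\nu y)_\infty\le R+\nu(s)_\infty+\nu\max_{1\le j<\nu}(D^jy)_\infty\, ,
$$
then $q\deg R\ge\lfloor\nu/2\rfloor N-O(q^{8/3})$.
\end{claim}

\begin{proof}
Let $\nu\le4e^{24}$ be the first order to which $Z$ is not regular. We may
assume $m_\nu>0$. Choose $l\ll1$ greater than $\deg c_j$ for all $j\le\nu$.
For $j<\nu$ and general $\gamma\in k$, the function $c_j+\gamma\sigma^l$
has degree $l$ by Claim \ref{claim4}, and its value at $z$ has pole divisor
$\max\{(D^jy)_\infty,l(s)_\infty\}$. By (\ref{eq4}), this divisor exceeds
$l(s)_\infty$ by one of degree $O(q^{5/3})$. With $l'=\nu(l+1)$, the
hypothesis on $R$ now gives
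$$
h(D^\nu y+s^{l'})\le l'h(s)+\deg R+O(q^{5/3})\, .
$$
But $c_\nu+\sigma^{l'}$ has degree $l'+m_\nu$. So (\ref{eq4}) and
Proposition \ref{prop2}(1) prove the claim.
\end{proof}

By (\ref{eq2}) and (\ref{eq3}) we can take $R=\nu R_0$. As
$\lfloor\nu/2\rfloor\ge\nu/3$, we obtain
\begin{equation}\label{eq5}
q\deg R_0\ge N/3-O(q^{8/3})\, .
\end{equation}
Then (\ref{eq2}) and Claim \ref{claim2} give $2gq\ge\frac43N-O(q^{8/3})$,
which proves Proposition \ref{prop1}.
\smallskip

{\bf 4. Proof of Proposition \ref{prop2}.} By Claim \ref{claim1}(2), the
map $F\mapsto F^*$ induces an automorphism $*$ of $\cK$. It raises
constants to the $q$th power and interchanges $(U,V,\sigma)$ with
$(A,B,\tau)$. Hence $\cK=\cK_2(\tau)$, where $\cK_2$ is the algebraic
closure of $k(A,B)$ in $\cK$. Choose surfaces $Y_1$ and $Y_2$ with function
fields $\cK_1$ and $\cK_2$, \'etale over the $(U,V)$-plane and the
$(A,B)$-plane. We shrink them as needed. Then $Z$ is birational to
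$Y_1\times\P^1$ and to $Y_2\times\P^1$, with coordinates $\sigma$ and
$\tau$ on the second factors.

Fixing $(A,B)$ in $H=0$ gives curves {\em of the first kind}, and fixing
$(U,V)$ gives curves {\em of the second kind}. A point of $Y_1$ and a
general slope $\sigma$ determine a branch of the first kind. Regularity to
order $j$ says that the $j$-jet of this branch extends to a morphism from
$Y_1\times\P^1$ to the space of $j$-jets of nonsingular branches. This
condition is independent of coordinates. By the formula for the inverse of
a power series, it has the following consequence:
\begin{enumerate}
\item[(R)] In any formal coordinates at a point of $Y_1$, and for $i\le j$,
the $i$th Taylor coefficient of the branch is a polynomial of degree at most
$2i-1$ in its slope, with regular coefficients.
\end{enumerate}
Applying $*$, we get the same for the curves of the second kind on $Y_2$.

Take a general point $O\in Y_1(k)$. For the local computations we translate
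$U,V$ so that they vanish at $O$. Put $\cR=k[[U,V]]$ and
$\cR'=k(\sigma)[[U,V]]$, and write $\gm$ for the maximal ideal of either
ring. The ring $\cR'$ is the completion of $Y_1\times\P^1$ at the generic
point of $O\times\P^1$, and it contains $A$ and $B$.

Choose general $\sigma_1,\sigma_2\in k$. The point $(O,\sigma_i)$ of $Z$
corresponds to a point $(O_i,\tau_i)$ of $Y_2\times\P^1$. Let $P_i(t)$ be
the value of $(U,V)$ at $(O_i,\tau_i+t)$. This is a rational
parametrization of a curve of the first kind, with
$P_i(t)=\kappa_i(1,\sigma_i)t+\cdots$ and $\kappa_i\ne0$. Put
$$
\Psi_i=H(P_i(t);A,B)\, .
$$
Modulo $\gm$, it vanishes for $t=0$ and for $\sigma=\sigma_i$, and its
derivative in $t$ at $t=0$ is $\kappa_i(\sigma_i-\sigma)H_V$. By Hensel's
lemma it has a unique root $t_i\in\gm\cR'$. This root is a unit multiple of
$H(O;A,B)$, and
\begin{equation}\label{eq6}
t_i\equiv\frac{V-\sigma U}{\kappa_i(\sigma_i-\sigma)}\pmod{\gm^2}\, .
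\end{equation}
Put $a=t_1/t_2$ and $b=t_1$. The residue of $a$ generates $k(\sigma)$, and
$b$ has order one. Both lie in the completed local ring of the
$(A,B)$-plane along the image of $O\times\P^1$, so this ring is
$k(a)[[b]]$. Thus $a,b$ are formal coordinates on $Y_2$ at the generic
point of that curve, and the curves of the first kind are the level curves
of $(a,b)$.

\begin{claim}\label{claim6}
If $Z$ is regular to order $\nu-1$, where $\nu\ge2$, then there are
generators $\alpha,\beta$ of the maximal ideal of $\cR$ such that
$b\equiv\alpha+\beta a\pmod{\gm^\nu}$.
\end{claim}

\begin{proof}
Write $P_i=(U_i,V_i)$. Then $t_i$ solves
$$
V_i(t)-V=\sum_{j\ge1}c_j\,(U_i(t)-U)^j\, .
$$
Modulo $\gm^\nu$ only the $c_j$ with $j<\nu$ matter, and they lie in
$\cR[\sigma]$. Modulo $\gm$, the derivative of this equation at $t=0$ is
$\kappa_i(\sigma_i-\sigma)$. So the coefficients of $t_i$ modulo $\gm^\nu$
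have no finite pole other than $\sigma_i$. The same argument with the $c_j'$
shows that they are regular at $\sigma=\infty$. In the same way, using the
curves of the second kind through $O_i$, the equation $\Psi_i=0$ has a
unique solution $\sigma=\sigma_i+w_i$ with $w_i\in\gm\,k(t)[[U,V]]$, and
modulo $\gm^\nu$ the coefficients of $w_i$ have no pole on $\P^1$ other than
$t=0$.

We define an effective Cartier divisor on $\P^1\times\P^1$ over
$\cR/\gm^\nu$, supported on $t(\sigma-\sigma_i)=0$. Near $(\sigma_i,0)$ its
equation is $\Psi_i$, which reduces there to a unit times
$t(\sigma-\sigma_i)$. Along the rest of $t=0$ its equation is $t-t_i$, and
along the rest of $\sigma=\sigma_i$ it is $\sigma-\sigma_i-w_i$. These
agree up to units on the overlaps, by the uniqueness in Hensel's lemma. As
$H^1(\P^1\times\P^1,\cO)=0$, the line bundle of the divisor is $\cO(1,1)$.
So it has a bilinear equation, and we obtain polynomials
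$\lambda_i,\ell_i\in\cR[\sigma]$ of degree one with
$$
t_i\lambda_i\equiv\ell_i\pmod{\gm^\nu}\, ,\qquad
\lambda_i\equiv\kappa_i(\sigma_i-\sigma)\pmod\gm\, .
$$

Write $\ell_i=v_i-\sigma u_i$. By (\ref{eq6}), $(u_i,v_i)\equiv(U,V)$
modulo $\gm^2$. Since $a$ is a unit, $\ell_2\in(\ell_1)+\gm^\nu$. Hence
$u_1v_2-v_1u_2=u_1\ell_2-u_2\ell_1$ lies in $(\ell_1)+\gm^{\nu+1}$. It
belongs to $k[[u_1,v_1]]$, so the substitution $v_1=\sigma u_1$ shows that
it lies in $\gm^{\nu+1}$. Changing $u_2,v_2$ modulo $\gm^\nu$, we can make
it zero. Then $\ell_2$ is a multiple of $\ell_1$ by a unit of $\cR$, and we
rescale $\lambda_2$ so that $\ell_2=\ell_1$. Now
$a\lambda_1\equiv\lambda_2$ modulo $\gm^{\nu-1}$. Write
$\ell_1=\alpha\lambda_1+\beta\lambda_2$ with $\alpha,\beta\in\cR$. These
generate the maximal ideal, and
$b\lambda_1\equiv\ell_1\equiv(\alpha+\beta a)\lambda_1$ modulo $\gm^\nu$.
\end{proof}

({\em Proof of Proposition \ref{prop2}(1).}) The specialization of $c_\nu$
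at $O$ has a pole at some finite $\sigma_0$, of order $m\le m_\nu$. We take
$\sigma_1,\sigma_2\ne\sigma_0$, so the residue of $a$ has a finite value
$a_0$ at $\sigma_0$. By Claim \ref{claim6}, in $\cR'=k(a)[[\alpha,\beta]]$
we can write
\begin{equation}\label{eq7}
b\equiv\alpha+\beta a+\sum_{j=0}^\nu r_j\,\beta^j(\alpha+\beta a)^{\nu-j}
\pmod{\gm^{\nu+1}}\, ,\qquad r_j\in k(a)\, .
\end{equation}

The curves of the first kind are obtained by fixing $a,b$. They are given by
$$
\alpha\equiv b-a\beta-\sum_jr_j\,\beta^jb^{\nu-j}\pmod{\gm^{\nu+1}}\, .
$$
For $2\le j\le\nu$, the $j$th Hasse derivative of $\alpha$ with respect to
$\beta$ lies in $\gm^{\nu-j}$, and its term in $\alpha^{\nu-j}$ has
coefficient $-r_j$. At $(O,\sigma_0)$ the slope is $-a_0$, which is finite.
So (R) shows that $r_j$ is regular at $a_0$ for $2\le j<\nu$. By the chain
rule, the $\nu$th Taylor coefficient at $O$ is a unit times $c_\nu$ plus a
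function regular at $\sigma_0$. So $r_\nu$ has a pole of order $m$ at
$a_0$.

The curves of the second kind are obtained by fixing $\alpha,\beta$. Let
$b_j$ be the $j$th Hasse derivative of $b$ with respect to $a$, reduced in
$\cR'/(b)=k(a)[[\beta]]$. In this ring $\alpha+\beta a\in(\beta^\nu)$. With
superscripts denoting Hasse derivatives, (\ref{eq7}) gives
$b_1\equiv\beta\pmod{\beta^\nu}$ and
$$
b_j\equiv\beta^\nu\sum_{i=0}^jr_{\nu-i}^{(j-i)}\pmod{\beta^{\nu+1}}
\qquad(2\le j\le\nu/2)\, .
$$
By (R), $b_j$ is a polynomial in $b_1$ over $k(a)$ of degree at most
$2j-1<\nu$. Having order at least $\nu$, it is zero. Hence the sum above
vanishes, and $r_\nu^{(j)}$ is regular at $a_0$. Its leading polar
coefficient shows that $\binom{-m}j=0$ in $k$ for $2\le j\le\nu/2$.
Therefore $(1+T)^m(1-mT)-1\in k[T]$ is divisible by
$T^{\lfloor\nu/2\rfloor+1}$. This polynomial is nonzero at $T=-1$ and has
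degree at most $m+1$. So $m\ge\lfloor\nu/2\rfloor$, which proves (1).
\smallskip

From now on $Z$ is regular to order $J=4e^{24}$.

\begin{claim}\label{claim7}
There are generators $\alpha,\beta$ of the maximal ideal of $\cR$,
algebraic over $k(U,V)$, such that $b=\alpha+\beta a$.
\end{claim}

\begin{proof}
For all but finitely many $\rho\in k$, we can substitute $\sigma=\rho$ in
$A$, $B$, $t_i$ and $P_i(t_i)$. The eight elements of $\cR$ so obtained
satisfy eight equations of degree at most $e$:
\begin{gather*}
H=H_U+\rho H_V=0\ \text{ at }(U,V;A,B)\, ,\qquad H(P_i;A,B)=0\, ,\\
H=H_A+(\tau_i+t_i)H_B=0\ \text{ at }(P_i;O_i)\qquad(i=1,2)\, .
\end{gather*}
The Jacobian matrix with respect to the eight unknowns is block triangular.
It is invertible at $O$, because $\sigma-\rho$ is a local parameter on the
curve of the second kind, $\rho\ne\sigma_i$, and $H_B\ne0$. In particular
the eight elements are algebraic over $k(U,V)$.

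Take three values of $\rho$, and let $\Theta$ be the determinant with the
three rows $(t_2,t_1,t_1t_2)=t_2(1,a,b)$. By Claim \ref{claim6},
$\Theta\in\gm^{J+1}$. Apply B\'ezout's theorem to the $24$ equations and
the quartic equation defining $\Theta$. It gives an irreducible relation
$F(U,V,\Theta)=0$ of degree at most $J$. Then $F(U,V,0)\in\gm^{J+1}$, so
$F(U,V,0)=0$, and hence $\Theta=0$. Now solve $b=\alpha+\beta a$ at two
values of $\rho$. The same relation holds at almost every third value, and
so it holds identically. By Claim \ref{claim6} with $\nu=2$, the elements
$\alpha,\beta$ generate the maximal ideal.
\end{proof}

A {\em flag} is a point $(\xi,\eta)\in\P^2\times\P^2$ with $\xi^t\eta=0$.

\begin{fact}\label{fact2}
If $(\xi,\eta)$ is a generic flag over $k$, then $k(\eta)$ is algebraically
closed in $\overline{k(\xi)}(\eta)$.
\end{fact}

\begin{proof}
The larger field is the function field of the generic line. A finite
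separable extension of $k(\eta)$ inside it defines a cover of the plane with
a section over that line. By Bertini's irreducibility theorem
\cite[Thm. 6.3]{jou}, the cover has degree one. If $w\in k(\eta)$ becomes a
$p$th power, then $dw$ vanishes along the generic line. So $dw=0$, and $w$
is a $p$th power in $k(\eta)$.
\end{proof}

By a {\em linearization} we mean a generic flag $(\xi,\eta)$ with
coordinates in $\bar\cK$ such that $k(\xi)$ is a separable extension of
$k(U,V)$, $k(\eta)$ is a separable extension of $k(A,B)$, and
$$
k(\xi,\eta)=k(\xi)(\sigma)=k(\eta)(\tau)\, .
$$

\begin{claim}\label{claim8}
A linearization exists. Any other has the form
$(\gamma\xi,\gamma^{-t}\eta)$ with $\gamma\in{\rm PGL}_3(k)$.
\end{claim}

\begin{proof}
Let $\cA$ be the algebraic closure of $k(U,V)$ in the fraction field of
$\cR$. Differentiating $b=\alpha+\beta a$ along the curves of the first
kind, we get
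\begin{equation}\label{eq8}
a=-(\alpha_U+\sigma\alpha_V)/(\beta_U+\sigma\beta_V)\, .
\end{equation}
So $\cK\subseteq\cA(\sigma)=\cA(a)$, and $\xi=(\alpha:\beta:-1)$,
$\eta=(1:a:b)$ form a generic flag. As $a,b$ are algebraic over $k(A,B)$,
Fact \ref{fact2} gives $\cK_2\subseteq k(a,b)$. Differentiating along the
curves of the second kind, we get
$$
\tau=(B_a+\beta B_b)/(A_a+\beta A_b)\, .
$$
Since $\tau$ is transcendental over $\cK_2$, this is a nonconstant M\"obius
function of $\beta$. Hence $k(a,b)$ is separable over $k(A,B)$, and
$k(\xi,\eta)=k(\eta)(\tau)\supseteq\cK$. It follows that
$U,V\in k(\xi)$. The Jacobian matrix in (\ref{eq8}) is invertible and has
entries in $k(\xi)$, which gives the remaining conditions.

For any linearization, Fact \ref{fact2} shows that $k(\eta)$ is the
algebraic closure of $k(A,B)$ in $\overline{k(U,V)}(\sigma)$. So two choices
of $\eta$ differ by a birational map of $\P^2$. This map takes the generic
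line birationally onto a line, so it is linear.
\end{proof}

({\em Proof of Proposition \ref{prop2}(2).}) We return to the original
coordinates $U,V$. Fix a linearization and write $(U,V)=\pi_1(\xi)$ and
$(A,B)=\pi_2(\eta)$. By Claim \ref{claim8}, $k(\xi,\eta)$ is Galois over
$\cK$, with a group $\Sigma\subset{\rm PGL}_3(k)$.

Each $\pi_i$ is separable and maps a general line birationally onto a curve
of degree at most $e$. So it is given by forms of degree at most $e$. It is
finite and \'etale over an open set $\Omega_i\subseteq\A^2$, obtained by
removing the images of its ramification curve and of the exceptional curves
over its base points. Each irreducible curve removed has degree at most
$3e^2<n$. Hence $(x,y)$, $(x^q,y^q)$ and $(x^{q^2},y^{q^2})$ lie in both
$\Omega_1$ and $\Omega_2$. Over the smooth locus of
$Z\cap(\Omega_1\times\Omega_2)$, the variety of flags is the normalization
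of $Z$ in $k(\xi,\eta)$. So its geometric fibres there are orbits of
$\Sigma$.

Extend $*$ to $\bar\cK$. Then $(\eta^*,\xi^*)$ is a linearization, so
$\xi^*=M\eta$ and $\eta^*=M^{-t}\xi$ for some $M\in{\rm GL}_3(k)$. Hence
$\pi_2=\pi_1^{(q)}\circ M$ and $\pi_1=\pi_2^{(q)}\circ M^{-t}$. This says
that the map of flags
$$
\Phi(\xi,\eta)=(M^t\eta^q,\,M^{-1}\xi^q)
$$
lifts the map $(U,V;A,B)\mapsto(A^q,B^q;U^q,V^q)$ of $Z$. Its composite with
an element of $\Sigma$ is a lift of the same form.

Let $(\xi_0,\eta_0)$ be a flag over $z$, with coordinates in $\bar K$. The
line $\eta_0$ is mapped by $\pi_1$ onto the component of
$H(U,V;x^q,y^q)=0$ through $(x,y)$. By Claim \ref{claim2} it contains a
point $\xi_1$ over $(x^{q^2},y^{q^2})$. The flags $(\xi_1,\eta_0)$ and
$\Phi(\xi_0,\eta_0)$ lie over the same smooth point
$(x^{q^2},y^{q^2};x^q,y^q)$ of $Z$. Composing $\Phi$ with an element of
$\Sigma$, we may assume that they are equal. Thus $\eta_0=M^{-1}\xi_0^q$.

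By the Lang--Steinberg theorem \cite[Thm. 10.1]{steinberg}, there is
$\gamma\in{\rm GL}_3(k)$ with $\gamma^tM^{-1}\gamma^{(q)}=1$. Changing
coordinates by $\gamma$, we may assume $M=1$. Then $\xi_0^t\xi_0^q=0$, so
$\xi_0$ is a generic point of $\cH$. Moreover
$$
\pi_2(\xi^q)=\pi_1(\xi)^q\, ,\qquad\pi_1(\eta^q)=\pi_2(\eta)^q\, ,
$$
so $\pi_1$ commutes with the Frobenius over $\fq$. It therefore defines a
separable cover $\cH\to\cX$ over $\fq$. If $\xi'$ is a conjugate of $\xi_0$
over $K$, then $(\xi',\xi'^q)$ is a flag over $z$, so
$\xi'\in\Sigma\xi_0$. Hence the cover is Galois, and $\cX$ is a Hermitian
quotient. This completes the proof of Proposition \ref{prop2}.
\smallskip

{\bf 5. Case of embedded curves.} Here we deduce the other two theorems
from \S3.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $n$ be the degree of $\cX$ and $E$ a rational hyperplane section. Let
$W$ be the $\fq$-space of linear forms divided by the one defining $E$, and
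fix a separating $x\in W$. For $y\in W$ define $R_x$, $R_y$ and $R_0$ as in
\S3 using this $E$, with $R_0=R_x$ if $dy=0$.

For every $P\in\cX$ there is $w\in W\otimes k$ with $v_P(dw)\le0$. Outside
$E$ this holds because $\cX$ is nonsingular. On $E$ it holds because both
$-v_P(E)$ and $1-v_P(E)$ occur as valuations, and one of them is prime to
$p$. So $v_P(R_0)\le2v_P(E)$ for all $y$ outside a proper subspace of $W$.
The mean value of $\deg R_0$ over $y\in W$ is therefore at most
$2n+\deg R_x/q^2\le3n$, and $\deg R_0\le6n$ for at least half of the $y$.
Those $y$ with $dy=0$ or $k(x,y)\ne K$ lie in at most $n$ proper subspaces.
Hence some $y$ gives a plane model of degree at most $n$ with
$h(s)=2g+O(q)$.

For this model Claim \ref{claim2} gives $2gq=\delta N+O(q^{8/3})$, and
$\delta\ge1$ because $g\gg q^2$. If $\delta=1$, then $\cX$ is a Hermitian
quotient, since (\ref{eq5}) would contradict $\deg R_0\ll q$. Conversely, a
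Hermitian quotient is maximal, so it has $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
If $n\ge3q$, then $N\le n(q^2+1)\le n^2q/2$. So we may assume $n<3q$ and
$N\ge q^{3-c}$, and we apply \S3 to the given model. The effective divisor
$R_f=\div(f_V(x,y))+(n-1)E$ has degree $n(n-1)$. As $s=-f_U/f_V$, we have
$R_f\ge(s)_\infty$. If $\delta\ge2$, the theorem follows from Claim
\ref{claim2}.

Let $\delta=1$. The coefficient of $u^\nu$ in $f(\tilde x,\tilde y)=0$
expresses $f_VD^\nu y$ as a polynomial of degree at most $\nu$ in the $D^jy$
with $1\le j<\nu$. Its coefficients are polynomials in $x,y$ of degree less
than $n$. So Claim \ref{claim5} applies with $R=R_f-(s)_\infty$. It gives
$qn^2-q\,h(s)\ge N-O(q^{8/3})$, and hence $2N\le qn^2+O(q^{8/3})$.

Finally let $\delta=0$. Then $\sigma$ is the constant $s$ on $\cC$. By Claim
\ref{claim1}(2), $\tau$ is the constant $s^q$ on $Q^{(q)}=0$, and in
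particular $H_A(z)+s^qH_B(z)=0$. Apply $w\mapsto\tilde w$ to this identity
and to $H(z)=0$. Since $x^q=\tilde x^q-u^q$ and
$y^q\equiv\tilde y^q-\tilde s^qu^q$ modulo $u^{2q}$, we get
$H(\tilde x,\tilde y;x^q,y^q)\equiv0$ modulo $u^{2q}$. So $Q^{(q)}$ has
order at least $2q$, and $dn\ge2q$ by B\'ezout's theorem. By Claim
\ref{claim2}, $N=q^2n/d+O(q^{8/3})\le n^2q/2+O(q^{8/3})$.
\end{proof}
\smallskip

{\bf 6.} We end with three examples concerning the constants. Here
$q\to\infty$, and $\sim$ means that the quotient tends to $1$.

(1) Fix $\delta\ge1$, and let $F\in\F_q[T]$ be separable of degree $\delta$
with $F(0)\ne0$. The curve
$$
y^{q+1}=F(x^{q+1})
$$
is embedded by $(1:x:\dots:x^\delta:y)$ with degree $\delta(q+1)$, and
$2g-2=(q+1)(\delta q-2)$. Every $x\in\fq$ which is not a branch point
splits completely, because $F(x^{q+1})\in\F_q^*$. So
$N\sim q^3\sim2gq/\delta$, and every $\delta$ occurs in Theorem \ref{thm2}.

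(2) Let $q$ be odd and $\gamma\in\F_q\setminus\{0,1/4\}$. The plane curve
$$
y^{q+1}=x^{q+1}+x^{(q+1)/2}+\gamma
$$
is nonsingular of degree $n=q+1$. For $x\in\fq$, the right side lies in
$\F_q$ exactly when $x$ is a square. So $N\sim q^3/2\sim n^2q/2$, and the
curve is not maximal. Thus the constant $\frac12$ in Theorem \ref{thm3} is
sharp.

(3) Let $q$ be odd and consider the double cover of the Hermitian curve
given by
$$
y^q+y=x^{q+1}\, ,\qquad w^2=x^q+x\, .
$$
It is branched at $q^2+1$ rational points. All the other rational points
split, since the elements of $\F_q$ are squares in $\fq$. Hence
$g=(3q^2-2q-1)/2$ and $N=2q^3-q^2+1\sim\frac43gq$, while $x$ has degree
$2q$. So the best constant in Theorem \ref{thm1} lies between $\frac43$ and
$\frac74$, and Theorem \ref{thm2} becomes false if the bound on the degree
is replaced by a bound on the gonality.

\end{document}
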